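# A short proof of the Goldstein–Schlag theorem on the integrated density of states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldstein and Schlag considered quasi-periodic Schrödinger operators with positive Lyapunov exponent whose potential is close to a trigonometric polynomial of degree $k_0$. They proved that the integrated density of states is Hölder continuous of every order below $1/(2k_0)$. We give a short proof of the full theorem from classical facts. It uses no avalanche principle, no previously known large deviation theorem, and nothing from Avila's global theory. A short additional argument shows that the density of states is absolutely continuous wherever the Lyapunov exponent is positive, for every analytic potential and every Diophantine frequency.

## 1. Results and earlier work

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from a real number $x$ to $\mathbb Z$. For irrational $\omega$ and real-analytic $V:\mathbb T\to\mathbb R$, consider
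$$(H(x)\psi)(j)=-\psi(j+1)-\psi(j-1)+V(x+j\omega)\psi(j)$$
on $\ell^2(\mathbb Z)$. Write $H_J(x)$ for the Dirichlet restriction to an interval $J$, and $L(\omega,V,E)$ for the Lyapunov exponent. The density of states $\mu=\mu_{\omega,V}$ is the average over $x$ of the spectral measure of $H(x)$ at $\delta_0$. Its distribution function is the integrated density of states (IDS). Put
$$\mathbb T_{c,a}=\{\omega:\ \|n\omega\|\ge c\,n^{-1}(\log n)^{-a}\text{ for all }n\ge2\}.$$

**Theorem A** (Goldstein–Schlag [GS, Theorem 1.1]). *Let $V_0$ be a real trigonometric polynomial of degree $k_0\ge1$, let $\omega_0\in\mathbb T_{c,a}$, and let $\gamma_0,\rho_0>0$. There is $\tau_0>0$ such that for every $0<\alpha<1/(2k_0)$ there is $\eta_0>0$ with the following property.*

*Let $V$ be $1$-periodic, real on $\mathbb R$, and holomorphic with $|V-V_0|\le\tau_0$ on $|\operatorname{Im}x|<\rho_0$. Let $\omega\in\mathbb T_{c,a}$ with $|\omega-\omega_0|\le\tau_0$, and let $E\in\mathbb R$ satisfy $L(\omega_0,V_0,E)\ge\gamma_0$. Then for $0<\eta\le\eta_0$,*
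$$\mu_{\omega,V}([E-\eta,E+\eta])\le\eta^\alpha. \tag{1}$$
*If also $\eta\ge N^{-2k_0}$, then*
$$\int_{\mathbb T}\#\big(\operatorname{sp}H_{[1,N]}(x)\cap[E-\eta,E+\eta]\big)\,dx\le N\eta^\alpha. \tag{2}$$

In [GS], (2) is stated for $\eta=N^{-1+\delta}$ and large $N$, which lies in this range.

The same argument gives more. Let $\beta(\omega)=\limsup_{q\to\infty}q^{-1}\log(1/\|q\omega\|)$, which vanishes for every Diophantine $\omega$. Avila's acceleration [A] is $\kappa(E)=\lim_{y\downarrow0}(L_y-L)/(2\pi y)$, where $L_y$ is the Lyapunov exponent of the potential $V(\cdot+iy)$.

**Theorem B.** *Let $V$ be real-analytic and $\beta(\omega)=0$.*

1. *If $L(E_0)>0$ and $\kappa(E_0)\le k$ for an integer $k\ge1$, then near $E_0$ the IDS is Hölder continuous of every order below $1/(2k)$.*
2. *The measure $\mu$ is absolutely continuous on $\{E:L(E)>0\}$.*

### Earlier work

Hölder continuity with some exponent was proved in [GS0]. Bourgain [B] obtained exponents arbitrarily close to $1/2$ for the almost Mathieu operator at large coupling. The proof of Theorem A in [GS] uses large deviation theorems for Dirichlet determinants, avalanche principle expansions, and a detailed study of their Jensen averages.

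Han and Schlag [HS1] replaced $k_0$ by $\kappa(E)$, relying on that proof. Their later paper [HS2] covers all Diophantine frequencies and block Jacobi matrices, and contains the simplest previous proof I know. In the scalar case it takes as input:

- the large deviation theorem for transfer matrices;
- a rate of convergence for $L$, obtained from the avalanche principle;
- the large deviation theorem for determinants [GS, Proposition 2.11];
- the global zero count of [HS1];
- continuity of $L$, and quantization and semicontinuity of $\kappa$.

Hölder continuity for some Liouville frequencies is proved in [HS3]. Ye and You [YY] showed that no exponent above $1/(2k_0)$ is possible in general.

Absolute continuity was proved for almost every frequency in [GS, Theorem 1.3]. For a fixed frequency it is known for the noncritical almost Mathieu operator [AD], its perturbations [GJZ], noncritical type I operators [GJ], and large coupling [WXYZ, LWYZ].

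### What is new

The proof of Theorem A, in Sections 2–6, needs none of the five inputs above. It rests on two observations.

First, if a transfer matrix of length $n$ is unusually small, then so are $K$ products of length $K+n$ that contain it. The norms of these products are essentially the values of one polynomial, of degree less than $(2k_0+1)K$, at $K$ points of an orbit. Some of these points have at most $2k_0$ roots nearby. This gives the required lower bound directly.

Second, that bound also holds at complex energies, where it becomes a differential inequality for $L(E+i\eta)$. Integrating the inequality gives the stability of $L$ under perturbation, with no induction on scales.

To my knowledge, Theorem B(1) is new for non-Diophantine $\omega$, and Theorem B(2) is new in this generality. The endpoint exponent is not claimed. The results of [GS] on zeros of determinants and separation of eigenvalues are neither used nor reproved.

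Several ideas are borrowed. The pigeonhole count over disjoint discs along an orbit is from [HS2, Section 3], which refines [GS]. Treating transfer matrices as polynomials of degree proportional to their length goes back to Jitomirskaya [J]. Choosing the largest of four Dirichlet determinants is from [BG]. Deducing absolute continuity from Hölder continuity and an exceptional set of dimension zero is from [GS].

## 2. Notation and classical facts

Fix $h>0$. Let $\mathcal A$ be the space of $1$-periodic functions that are continuous on $|\operatorname{Im}x|\le h$, holomorphic inside, and real on $\mathbb R$. It carries the supremum norm of the strip. Fix $\Omega\subset\mathbb T$ such that
$$\inf_{\omega\in\Omega}\|q\omega\|\ \text{ is positive for all }q\ge1\text{ and is }e^{-o(q)}\text{ as }q\to\infty. \tag{3}$$
We will take $\Omega=\mathbb T_{c,a}$, or $\Omega=\{\omega\}$ with $\beta(\omega)=0$.

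For $p=(\omega,V,z)\in\Omega\times\mathcal A\times\mathbb C$, let
$$M_n(x)=\prod_{j=n}^{1}\begin{pmatrix}V(x+j\omega)-z&-1\\1&0\end{pmatrix},\qquad\text{so that}\quad M_{n+k}(x)=M_n(x+k\omega)M_k(x).$$
Matrices carry the Hilbert–Schmidt norm. It is submultiplicative, and $\|M_n\|\ge1$ because $\det M_n=1$. Put
$$L(p)=\inf_n\frac1n\int_{\mathbb T}\log\|M_n(x)\|\,dx,\qquad \Lambda(p)=\inf_n\frac1n\log\sup_{|\operatorname{Im}x|\le h}\|M_n(x)\|.$$
Both infima are limits, by subadditivity. Both are upper semicontinuous in $p$, and $\Lambda\ge L$.

Besides elementary analysis and linear algebra, we use the following facts.

- **Thouless formula** [CS]. For every $z\in\mathbb C$, $L(\omega,V,z)=\int\log|s-z|\,d\mu(s)$. Also, $\mu$ is the weak limit of the normalized, $x$-averaged eigenvalue counting measures of $H_{[1,N]}(x)$.
- **Denjoy–Koksma inequality** [H, Chapter VI]. If $r/q$ is in lowest terms and $|\omega-r/q|<q^{-2}$, then $\big|\sum_{k=0}^{q-1}\varphi(x-k\omega)-q\int\varphi\big|\le\operatorname{Var}\varphi$ for every $x$ and every $\varphi$ of bounded variation on $\mathbb T$.
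- **Fejér–Riesz theorem.** A positive trigonometric polynomial of degree $d$ equals $|P(e(x))|^2$ for a polynomial $P$ of degree $d$.

We also need Furman's uniform upper bound [F], whose proof we recall.

**Lemma 1.** *For every $p_0$ and $\delta>0$ there is $C$ such that $\|M_n(x)\|\le Ce^{n(L(p_0)+\delta)}$ for all $n\ge0$, all $x\in\mathbb T$, and all $p$ in a neighborhood of $p_0$.*

*Proof.* At $p_0$, choose $\ell$ with $\int\log\|M_\ell\|<\ell(L(p_0)+\delta)$. Cut $M_r$ into blocks of length $\ell$ and two shorter end pieces, and average over the $\ell$ possible offsets. This gives
$$\log\|M_r(x)\|\le\frac1\ell\sum_{j=0}^{r-1}\log\|M_\ell(x+j\omega)\|+O(\ell).$$
By uniform equidistribution, $\sup_{\mathbb T}\|M_r\|<e^{r(L(p_0)+\delta)}$ for some $r$. This persists for $p$ near $p_0$, and submultiplicativity gives the bound for all $n$. ∎

## 3. A polynomial along an orbit

Given $\omega\in\Omega$ and an integer $K\ge1$, let $q$ minimize $\|q\omega\|$ over $1\le q\le K$, and put $\rho=\|q\omega\|$. Dirichlet's principle gives $\rho<1/K$. By minimality, $q$ is coprime to the integer nearest $q\omega$, so the Denjoy–Koksma inequality applies to $q$. As $K\to\infty$, (3) gives first $q\to\infty$ and then
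$$q^{-1}\log(3/\rho)\to0,\quad\text{uniformly in }\omega\in\Omega. \tag{4}$$

Call $K$ *adapted* to $\omega$ if $q$ divides $K$. For every integer $K_0\ge1$ there is an adapted $K\in(K_0,2K_0]$: take the minimizer $q$ for $2K_0$, and let $K$ be its largest multiple not exceeding $2K_0$.

**Lemma 2.** *Let $m\ge1$ be an integer, let $0<\theta<1$, and let $K$ be adapted to $\omega\in\Omega$. Let $P$ be a polynomial of degree $d\le(1-\theta)(m+1)K$ with*
$$|P(e(x))|\le1\ \text{ on }\mathbb T,\qquad\int_{\mathbb T}\log|P(e(x))|\,dx\ge-B.$$
*Then for $0<t\le1$, outside a set of $x\in\mathbb T$ of measure at most $Kdt$,*
$$\max_{0\le k<K}|P(e(x-k\omega))|\ge t^m\exp\big(-\theta^{-1}(B+o(K))\big).$$
*The term $o(K)$ depends only on $K$, $m$ and $\Omega$.*

*Proof.* Write $P(w)=c_0\prod_j(w-\zeta_j)$ and $w_k=e(x-k\omega)$. The mean of $\log|P|$ over the circle of radius $\rho$ about $w$ is
$$u(w)=\log|c_0|+\sum_j\log\max(|w-\zeta_j|,\rho)\ \ge\ \log|P(w)|.$$
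The maximum principle gives $|P(w)|\le\max(1,|w|)^d$. Hence $u\le d\rho\le m+1$ on the unit circle.

On the unit circle, each term of the sum is monotone on two complementary arcs and has oscillation at most $\log(3/\rho)$. So $\operatorname{Var}u\le2d\log(3/\rho)$. Apply Denjoy–Koksma to $K/q$ blocks of length $q$, and use (4):
$$\frac1K\sum_{k=0}^{K-1}\big(m+1-u(w_k)\big)\le m+1+B+\frac{2d}{q}\log\frac3\rho=B+o(K). \tag{5}$$

The $K$ discs $D(w_k,\rho)$ are disjoint, since $|w_k-w_l|\ge4\|(k-l)\omega\|\ge4\rho$ for $k\ne l$. At most $d/(m+1)\le(1-\theta)K$ of them contain more than $m$ roots, counted with multiplicity. So at least $\theta K$ of them contain at most $m$ roots. The summands in (5) are nonnegative, so one of these latter discs has
$$u(w_k)\ge-\theta^{-1}(B+o(K)).$$
For this $k$, at most $m$ factors differ from $1$ in the product
$$|P(w_k)|=e^{u(w_k)}\prod_j\min\big(1,|w_k-\zeta_j|/\rho\big).$$
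The claimed bound therefore holds unless $|e(x-l\omega)-\zeta_j|<t$ for some $0\le l<K$ and some $j$. Each of these $Kd$ conditions holds on a set of measure at most $t$. ∎

## 4. A lower bound for transfer matrices

For an integer $m\ge2$, define
$$\mathcal G_m=\{p\in\Omega\times\mathcal A\times\mathbb R:\ L(p)>0,\ \ \Lambda(p)<L(p)+\pi(m+1)h\}.$$
In Lemmas 3 and 4 we fix $p_0\in\mathcal G_m$ and write $L_0=L(p_0)$. Neighborhoods of $p_0$ in these lemmas include complex energies.

**Lemma 3.** *For every $\varepsilon>0$ there are $\delta>0$, $n_0$, and a neighborhood $U$ of $p_0$ with the following property. If $p\in U$ and $L(p)\ge L_0-\delta$, then for all $n\ge n_0$ and $t>0$,*
$$\operatorname{mes}\{x\in\mathbb T:\ \|M_n(x)\|<t^me^{n(L_0-\varepsilon)}\}\le e^{\varepsilon n}t.$$

*Proof.* We may assume $t\le1$. Since $p_0\in\mathcal G_m$, we can choose $\nu,\sigma>0$ and $0<\theta<1$ with
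$$\Lambda(p_0)<L_0+2\pi\nu h-\sigma,\qquad 2\nu<(1-\theta)(m+1).$$
Fix an integer $A\ge L_0/\sigma$ with $2\nu(1+1/A)\le(1-\theta)(m+1)$, and put $\delta=\theta\varepsilon/(12A)$. By Lemma 1, the definition of $\Lambda$, and submultiplicativity, there is a neighborhood $U$ of $p_0$ on which, for all $j\ge0$,
$$\sup_{\mathbb T}\|M_j\|\le Ce^{j(L_0+\delta)},\qquad\sup_{|\operatorname{Im}x|\le h}\|M_j\|\le Ce^{j(L_0+2\pi\nu h-\sigma)}. \tag{6}$$
Here and below, constants are independent of $p\in U$, $n$, $x$ and $t$. Choose $K\in(An,2An]$ adapted to $\omega$, and set $N=K+n\le3An$.

*Step 1: replace $M_N$ by a polynomial.* Let $T$ be the part of the Fourier series of $M_N$ with frequencies $|j|\le\nu N$. The $j$th Fourier coefficient is at most $e^{-2\pi h|j|}$ times the supremum over the strip. Since $\sigma N\ge nL_0$, (6) gives
$$\sup_{\mathbb T}\|M_N-T\|\le Ce^{N(L_0-\sigma)}\le Ce^{KL_0}.$$
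By Fejér–Riesz, there is a polynomial $P$ with
$$|P(e(x))|^2=\|T(x)\|^2+e^{2KL_0},\qquad\deg P\le2\nu N\le(1-\theta)(m+1)K.$$
Thus, on $\mathbb T$,
$$C^{-1}\|M_N(x)\|\le|P(e(x))|\le\|M_N(x)\|+Ce^{KL_0}. \tag{7}$$
In particular $|P(e(x))|\le Ce^{N(L_0+\delta)}$, while
$$\int\log|P(e(x))|\,dx\ge NL(p)-C\ge N(L_0-\delta)-C.$$
Divide $P$ by its upper bound and apply Lemma 2 with $B=2\delta N+C$. Outside a set of measure at most $(m+1)K^2t$, we obtain
$$\max_{0\le k<K}|P(e(x-k\omega))|\ge t^m\exp\big(N(L_0+\delta)-2\delta N/\theta-o(n)\big). \tag{8}$$

*Step 2: each long product contains $M_n(x)$.* For $0\le k<K$,
$$M_N(x-k\omega)=M_{K-k}(x+n\omega)\,M_n(x)\,M_k(x-k\omega).$$
By (6), (7), and $\|M_n(x)\|\ge1$, it follows that
$$|P(e(x-k\omega))|\le Ce^{K(L_0+\delta)}\|M_n(x)\|.$$
Compare this with (8), and note that $2\delta N/\theta\le\varepsilon n/2$. Outside the exceptional set,
$$\|M_n(x)\|\ge t^m\exp\big(nL_0-\varepsilon n/2-o(n)\big).$$
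For large $n$ we have $o(n)\le\varepsilon n/2$ and $(m+1)K^2\le e^{\varepsilon n}$, which proves the lemma. ∎

## 5. From transfer matrices to the density of states

**Lemma 4.** *Let $0<\alpha<1/m$. There are $\delta>0$ and a neighborhood $U$ of $p_0$ such that, if $p=(\omega,V,E+i\eta)\in U$, $\eta>0$, and $L(p)\ge L_0-\delta$, then*
$$\int\frac{\eta\,d\mu(s)}{(s-E)^2+\eta^2}\le\eta^{\alpha-1}. \tag{9}$$

*Proof.* Choose $\varepsilon>0$ with $4\varepsilon/L_0<1/m-\alpha$. Take $\delta$ and $U$ from Lemma 3, and shrink $U$ so that Lemma 1 holds on it with error $\varepsilon$. Shrinking $U$ further makes $\eta$ as small as we wish. Put
$$z=E+i\eta,\qquad\ell=\lceil L_0^{-1}\log(1/\eta)\rceil,\qquad n=2\ell,\qquad X(x)=\frac{e^{n(L_0+\varepsilon)}}{\|M_n(x)\|}.$$

Let $f_J=\det(H_J(x)-z)$, with $f_\emptyset=1$. Expanding these determinants gives the usual identity
$$M_n(x)=\begin{pmatrix}f_{[1,n]}&-f_{[2,n]}\\ f_{[1,n-1]}&-f_{[2,n-1]}\end{pmatrix}.$$
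Every $f_J$ is likewise an entry of a transfer matrix of length $|J|$. So Lemma 1 gives $|f_J|\le Ce^{|J|(L_0+\varepsilon)}$.

For each $x$, choose $J=[a,b]$ with $a\in\{1,2\}$ and $b\in\{n-1,n\}$ such that $|f_J|\ge\|M_n(x)\|/2$. By Cramer's rule, the symmetric matrix $G_J=(H_J(x)-z)^{-1}$ has entries
$$G_J(j,k)=f_{[a,j-1]}\,f_{[k+1,b]}/f_J\qquad(j\le k).$$
Therefore
$$|G_J(\ell,\ell)|\le CX,\qquad|G_J(\ell,a)|+|G_J(\ell,b)|\le Ce^{-\ell L_0}X\le C\eta X.$$
The entries of $G=(H(x)-z)^{-1}$ are at most $1/\eta$ in modulus. So the resolvent identity
$$G(\ell,\ell)=G_J(\ell,\ell)+G_J(\ell,a)G(a-1,\ell)+G_J(\ell,b)G(b+1,\ell)$$
gives $|G(\ell,\ell)|\le\min(CX,1/\eta)$.

Lemma 3 says that $\operatorname{mes}\{X>e^{2\varepsilon n}t^{-m}\}\le e^{\varepsilon n}t$. As $m\ge2$, this implies $\operatorname{mes}\{X>y\}\le e^{2\varepsilon n}y^{-1/m}$ for all $y>0$. Hence
$$\int_{\mathbb T}|G(\ell,\ell)|\,dx\le Ce^{2\varepsilon n}\int_0^{1/\eta}y^{-1/m}\,dy\le C\eta^{1/m-1-4\varepsilon/L_0}\le\eta^{\alpha-1}$$
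for small $\eta$. By translation invariance, the left side of (9) equals $\operatorname{Im}\int_{\mathbb T}G(\ell,\ell)\,dx$. ∎

We now remove the assumption $L(p)\ge L_0-\delta$.

**Proposition 5.** *The set $\mathcal G_m$ is open in $\Omega\times\mathcal A\times\mathbb R$, and $L$ is continuous on it. For every compact $\mathcal K\subset\mathcal G_m$ and $0<\alpha<1/m$ there is $\eta_0>0$ such that*
$$\mu_{\omega,V}([E-\eta,E+\eta])\le\eta^\alpha\qquad\text{for }(\omega,V,E)\in\mathcal K,\ \ 0<\eta\le\eta_0.$$

*Proof.* Fix $p_0\in\mathcal G_m$ and take $\delta,U$ from Lemma 4. That lemma remains true if $\delta$ is decreased, so $\delta$ may be taken arbitrarily small.

For a real parameter $(\omega,V,E)$, put $g(\eta)=L(\omega,V,E+i\eta)$. By the Thouless formula, $g$ is continuous and increasing on $[0,\infty)$, and for $\eta>0$ its derivative is the left side of (9).

For fixed $\eta>0$, $g(\eta)$ is continuous in $(\omega,V,E)$. Indeed, $\mu$ has locally uniformly bounded support and its moments $\int\langle\delta_0,H(x)^j\delta_0\rangle\,dx$ are continuous in $(\omega,V)$, so $\mu$ is weakly continuous. At $p_0$ we have $g(\eta)\ge L_0$.

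We can therefore choose first $\eta_0>0$, and then a neighborhood $W$ of $p_0$ in $\Omega\times\mathcal A\times\mathbb R$, such that on $W$
$$\eta_0^\alpha/\alpha<\delta/2,\qquad g(\eta_0)>L_0-\delta/2,\qquad(\omega,V,E+i\eta)\in U\ \text{ for }0\le\eta\le\eta_0.$$

Fix a parameter in $W$. Suppose $g$ takes the value $L_0-\delta$ on $[0,\eta_0]$, say at $\eta_1$. Then Lemma 4 applies throughout $(\eta_1,\eta_0]$, and
$$\delta/2<g(\eta_0)-g(\eta_1)\le\int_0^{\eta_0}\eta^{\alpha-1}\,d\eta<\delta/2.$$
This is impossible. So $g>L_0-\delta$ on $[0,\eta_0]$, and (9) holds for all $0<\eta\le\eta_0$. In other words, on $W$,
$$L>L_0-\delta\qquad\text{and}\qquad\mu([E-\eta,E+\eta])\le2\eta^\alpha\quad(0<\eta\le\eta_0).$$

Since $\delta$ was arbitrarily small, $L$ is lower semicontinuous at $p_0$, and hence continuous there. Since $\Lambda$ is upper semicontinuous, $\mathcal G_m$ is open. Finally, cover $\mathcal K$ by finitely many sets $W$, and absorb the factor $2$ by starting with a slightly larger $\alpha$. ∎

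## 6. Proofs of Theorem A and Theorem B(1)

**Proof of (1).** Take $\Omega=\mathbb T_{c,a}$, which is compact, together with $h=\rho_0/2$ and $m=2k_0$. Put $R=\sup_{\mathbb T}|V_0|+4$. By upper semicontinuity, the set
$$F=\{E\in[-R,R]:L(\omega_0,V_0,E)\ge\gamma_0\}$$
is compact.

For the potential $V_0$, the matrix $M_n$ is a trigonometric polynomial of degree at most $k_0n$. The maximum principle gives
$$\sup_{|\operatorname{Im}x|\le h}\|M_n\|\le e^{2\pi k_0nh}\sup_{\mathbb T}\|M_n\|.$$
By Lemma 1, $\Lambda\le L+\pi mh$. Hence $\{(\omega_0,V_0)\}\times F\subset\mathcal G_m$.

Since $\mathcal G_m$ is open, there is $\tau_0\in(0,1]$ such that $(\omega,V,E)\in\mathcal G_m$ for all $\omega,V$ as in Theorem A and all $E\in F$. This choice does not involve $\alpha$. By Montel's theorem these triples form a compact set, so Proposition 5 gives (1) for $E\in F$. If $|E|>R$ and $\eta<1$, the interval $[E-\eta,E+\eta]$ misses the spectrum, and (1) is trivial.

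**Proof of (2).** The matrix $H_{[1,rN]}(x)$ differs from $\bigoplus_{j=0}^{r-1}H_{[1,N]}(x+jN\omega)$ by a Hermitian matrix of rank at most $2r$. By the min–max principle, their eigenvalue counts in a closed interval $I$ differ by at most $4r$. Integrate in $x$, divide by $r$, and let $r\to\infty$. This gives
$$\int_{\mathbb T}\#\big(\operatorname{sp}H_{[1,N]}(x)\cap I\big)\,dx\le N\mu(I)+4.$$
If $\eta\ge N^{-2k_0}$, then $4\le4N\eta^{1/(2k_0)}$. Apply (1) with an exponent strictly between $\alpha$ and $1/(2k_0)$, and decrease $\eta_0$. This proves (2) and completes the proof of Theorem A. ∎

**Proof of Theorem B(1).** Take $\Omega=\{\omega\}$ and $h$ small. The proof of Lemma 1 also applies on the lines $\operatorname{Im}x=\pm h$, and $L_h=L_{-h}$ because $V$ and $E_0$ are real. The maximum principle then gives
$$\Lambda\le L_h=L+2\pi\kappa(E_0)h+o(h).$$
So $(\omega,V,E_0)\in\mathcal G_{2k}$ for small $h$. Apply Proposition 5 to a compact interval of energies around $E_0$. ∎

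## 7. Absolute continuity: proof of Theorem B(2)

Fix $\omega$ and $V$, take $\Omega=\{\omega\}$, and choose $h$ with $V\in\mathcal A$. Suppose $L_0=L(E_0)>0$. Then $(\omega,V,E_0)\in\mathcal G_m$ for large $m$.

Apply Lemma 3 with $\varepsilon=L_0/(2m+2)$ and $t=e^{-2\varepsilon n}$. By Proposition 5, its hypothesis holds on a compact interval $I$ centered at $E_0$, on which the Hölder bound also holds. With $\gamma=\min(\varepsilon,1)$, we get
$$\int_{\mathbb T}\|M_n(x)\|^{-1}\,dx\le Ce^{-\gamma n}\qquad(E\in I). \tag{10}$$
It suffices to prove that $\mu$ is absolutely continuous in the interior of $I$. Write
$$\Delta_tf(E)=f(E+t)+f(E-t)-2f(E).$$

**Step 1: exponentially good approximation of $L$.** Let $a_n(E)=\int\log\|M_n(x)\|\,dx$. Put $M=M_{n-1}(x+\omega)$, $X=M_1(x+n\omega)$, and $Y=M_1(x)$. Then
$$a_{n+1}-2a_n+a_{n-1}=\int_{\mathbb T}\log\frac{\|XMY\|\,\|M\|}{\|XM\|\,\|MY\|}\,dx.$$
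The fraction equals $1$ if $M$ is replaced by a matrix of rank one. Since $\det M=1$, there is such a matrix within distance $1$ of $M$. The replacement changes each of the four norms by $O(1)$, and each is comparable to $\|M\|$. So the integrand is $O(\|M\|^{-1})$.

By (10), $a_{n+1}-a_n$ converges exponentially fast. Its limit is $L$, because $a_n/n\to L$. Thus
$$|L-(a_{n+1}-a_n)|\le Ce^{-\gamma n}\quad\text{on }I. \tag{11}$$
An estimate of this type was obtained in [GS0] from the avalanche principle.

**Step 2: the approximants have few singularities.** Define $\widetilde M_n$ and $\tilde a_n$ as $M_n$ and $a_n$, with $V$ replaced by
$$V_n(x)=\sum_{|j|<n^2}\widehat V(j)e(jx)+2e^{-n^2}\cos(2\pi n^2x).$$
The difference $V-V_n$ is exponentially small in $n^2$. Telescoping the products, and using that both norms are at least $1$, gives
$$|a_n-\tilde a_n|\le C^n\sup_{\mathbb T}|V-V_n|=O(e^{-n})\quad\text{on }I.$$
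So (11) also holds with $\tilde a_n$ in place of $a_n$.

With $w=e(x)$, put
$$Q(w,E)=w^{2n^3}\sum_{i,j}\big((\widetilde M_n)_{ij}\big)^2.$$
This is a polynomial of degree $4n^3$ in $w$ and at most $2n$ in $E$. Its top and bottom coefficients in $w$ come from the upper left entry alone. They are independent of $E$ and have modulus $e^{-2n^3}$. For complex $E$ within distance $1$ of $I$, all its coefficients in $w$ are at most $C^n$ in modulus. By Cauchy's bound, every root $\zeta$ of $Q(\cdot,E)$ then satisfies $\big|\log|\zeta|\big|\le Cn^3$.

Consider the product of the distinct irreducible factors of $Q$. Its discriminant in $w$ is a nonzero polynomial in $E$ of degree at most $16n^4$. Let $\Sigma_n\subset\mathbb C$ be its set of zeros.

Let $E\in I$ and $0<r\le\min(1,\operatorname{dist}(E,\Sigma_n))$. On the disc $D(E,r)$, the roots of $Q$, listed with multiplicity, are nonvanishing holomorphic functions $\zeta_j$ of the energy. At real energies, $|Q|=\|\widetilde M_n\|^2>0$ on $|w|=1$. So the index set $S=\{j:|\zeta_j|>1\}$ is constant on $(E-r,E+r)$. On that interval Jensen's formula gives
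$$2\tilde a_n=-2n^3+\sum_{j\in S}\log|\zeta_j|.$$
The right side is harmonic on $D(E,r)$ and bounded there by $Cn^6$. The derivative estimates for harmonic functions yield
$$|\Delta_t\tilde a_n(E)|\le Cn^6t^2r^{-2}\qquad(0<t\le r/2). \tag{12}$$

**Step 3: conclusion.** Put $r_n=e^{-\gamma n/10}$. Let $Z$ be the set of $E\in I$ such that $\operatorname{dist}(E,\Sigma_n\cup\Sigma_{n+1})<r_n$ for infinitely many $n$. The $n$th condition confines $E$ to $O(n^4)$ intervals of length at most $2r_n$. By the Hölder bound and the Borel–Cantelli lemma, $\mu(Z)=0$.

Let $E\notin Z$ be an interior point of $I$. For small $t>0$, choose $n$ with $e^{-\gamma n}\le t^2<e^{-\gamma(n-1)}$. Then $r_n\asymp t^{1/5}$, and (11) and (12) give
$$|\Delta_tL(E)|\le Ct^2+Cn^6t^{8/5}\le Ct^{3/2}.$$
Also $0\le L(s)\le\log(C+|s|)$ on $\mathbb R$. Therefore
$$C_E:=\int_0^\infty|\Delta_tL(E)|\,t^{-2}\,dt<\infty.$$

For real $s$, the function $\log|z-s|$ is the Poisson integral of its boundary values in the upper half-plane. By the Thouless formula, the same holds for $L$. Hence
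$$\frac12\int\log\Big(1+\frac{\eta^2}{(s-E)^2}\Big)d\mu(s)=L(E+i\eta)-L(E)=\frac1\pi\int_0^\infty\frac{\eta\,\Delta_tL(E)}{t^2+\eta^2}\,dt\le C_E\,\eta.$$
It follows that $\mu([E-\eta,E+\eta])=O(\eta)$.

The singular part of $\mu$ is carried by the points where $\mu([E-\eta,E+\eta])/\eta\to\infty$ [R, Theorem 7.15]. In the interior of $I$, all such points lie in $Z$. Since $\mu(Z)=0$, the singular part vanishes there. ∎
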